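# Frobenius invariance of $G$-bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that isomorphism classes of bundles for a reductive group scheme over a semilocal $\mathbb F_p$-algebra are invariant under universal homeomorphisms, provided $p$ avoids an explicit set of primes. For the types $F_4$, $E_6$, $E_7$, $E_8$ this set is optimal. Applications are a positive answer to Serre's injectivity question for purely inseparable extensions, and the Grothendieck–Serre conjecture for such groups over a class of ramified $p$-henselian regular local rings of arbitrary dimension.

**MSC.** 14L15 (Primary), 11E72, 13A35, 14G17, 20G35 (Secondary)

## Introduction

Wedhorn [Wed] asks for which morphisms pullback of $G$-bundles is bijective on isomorphism classes, and treats closed immersions coming from henselian pairs. Here we treat universal homeomorphisms.

Fix a prime $p$. To an irreducible root system $\Phi$ attach the following set of primes.

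| type of $\Phi$ | $S(\Phi)$ |
|---|---|
| $A_n$ | $2$ and the prime divisors of $n+1$ |
| $B_n$, $C_n$, $D_n$ (except $D_4$) | $2$ |
| $D_4$, $G_2$, $F_4$, $E_6$, $E_7$ | $2,3$ |
| $E_8$ | $2,3,5$ |

This is Serre's set from [Ser], except that he does not include $3$ for $G_2$. We call a reductive group scheme $G$ over an $\mathbb F_p$-algebra *tame* if

1. $p\notin S(\Phi)$ for every irreducible component $\Phi$ of the root system of a geometric fiber, and
2. the radical of $G$ is split by a finite étale Galois covering of degree prime to $p$.

We first state an application in mixed characteristic.

**Theorem A** (Theorem 4.5). *Let $R$ be a noetherian normal semilocal domain with fraction field $K$, such that $p\neq0$ in $R$ and $(R,pR)$ is a henselian pair. Suppose that $R/pR$ has the same perfection as some regular semilocal domain. If $G$ is a reductive $R$-group scheme that is tame modulo $p$, then*
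$$H^1(R,G)\longrightarrow H^1(K,G)$$
*is injective.*

For regular $R$, this injectivity is predicted by the Grothendieck–Serre conjecture. The conjecture was proved for discrete valuation rings by Nisnevich [Nis] and Guo [Guo1], for rings containing a field by Fedorov and Panin [FP], [Pan], and for unramified rings by Liu [Liu]. For ramified rings, Guo [Guo2] recently treated quasi-split groups in dimension two.

Theorem A applies to the ramified regular rings given by an equation
$$p=z^{p^e}+h(y_1,\dots,y_n),$$
with $n$ and $h\in(y)^2$ arbitrary (Example 4.6). Their special fibers are purely inseparable hypersurfaces, for which resolution of singularities is not known in general. The group may be nonconstant and anisotropic.

Theorem A falls well short of the full ramified conjecture, which we do not prove. Our argument needs all three restrictions: the henselian condition, the condition on the special fiber, and tameness.

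The main result is the following.

**Theorem B** (Theorem 3.2). *Let $A\to B$ be a homomorphism of semilocal $\mathbb F_p$-algebras that induces a universal homeomorphism on spectra. For every tame reductive $A$-group scheme $G$, the map*
$$H^1(A,G)\longrightarrow H^1(B,G)$$
*is bijective.*

Serre [Ser] asked whether $H^1(k,G)\to H^1(k',G)$ is injective when $G$ is absolutely almost simple and no prime in his set divides $[k':k]$. Theorem B answers this positively for purely inseparable extensions (Corollary 3.3), and gives surjectivity as well. For the types $F_4$, $E_6$, $E_7$, $E_8$, Theorem B fails at every excluded prime (Proposition 3.4).

Theorem B rests on a periodicity property of Frobenius pullback. Bundles with this property were studied by Lange and Stuhler [LS].

**Theorem C** (Theorem 2.3). *Let $\Gamma$ be a tame split reductive group over $\mathbb F_p$. There is an integer $n\geq1$ such that, over every semilocal $\mathbb F_p$-algebra, every $\Gamma$-bundle is isomorphic to its pullback by the $n$-th power of Frobenius.*

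We prove this for certain nonconnected groups too. Applied to automorphism groups, it equips every tame reductive group over a semilocal ring with a Frobenius endomorphism. A second application of the same argument shows that this endomorphism acts with finite order on $H^1$.

The idea of reducing to the normalizer of a maximal torus and bounding the cohomology of twisted tori by a transfer is taken from Chernousov, Gille and Reichstein [CGR]. If $p$ does not divide the order of the Weyl group, Theorem C can also be deduced from their reduction of the structure group to a finite subgroup. What we add is the treatment of the remaining primes outside $S(\Phi)$, the passage to arbitrary twisted groups, and the consequences above.

### Notation

A ring is *semilocal* if it has finitely many maximal ideals. It need not be noetherian. Bundles are right torsors for the fppf topology, and $H^1(A,G)$ is their set of isomorphism classes. For a homomorphism $\varphi$ of group schemes, $\varphi_*$ denotes extension of the structure group. Reductive group schemes have connected fibers.

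For an $\mathbb F_p$-algebra $A$, we write $F$ for the absolute Frobenius of $\operatorname{Spec}A$ and $A^{\rm perf}$ for the colimit of $A$ along Frobenius. Relative Frobenius morphisms are denoted by $\mathrm{Fr}$. If $P$ is a $G$-bundle over $A$, then $\mathrm{Fr}^n\colon P\to F^{n*}P$ is equivariant along $\mathrm{Fr}^n\colon G\to F^{n*}G$. Hence
$$F^{n*}P\cong(\mathrm{Fr}^n)_*P. \tag{0.1}$$

## 1. Preliminaries on lattices and tame groups

### 1.1. Admissible lattices

Let $\Theta$ be a finite group. A *$\Theta$-lattice* is a free abelian group of finite rank with a $\Theta$-action. It is a *permutation lattice* if it has a $\Theta$-stable basis.

**Definition 1.1.** A $\Theta$-lattice $X$ is *admissible* if, for some integer $m\geq1$ prime to $p$, multiplication by $m$ on $X$ factors equivariantly through a permutation lattice. We call such an $m$ an *exponent* of $X$.

By clearing denominators, one sees that admissibility depends only on the $\Theta$-module $X\otimes\mathbb Z_{(p)}$. It is preserved by finite direct sums and by restriction along group homomorphisms.

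**Lemma 1.2.** *Let $\Theta'\subseteq\Theta$ be a subgroup of index prime to $p$. A $\Theta$-lattice $X$ that is admissible for $\Theta'$ is admissible for $\Theta$. In particular, every lattice is admissible if $p\nmid|\Theta|$.*

*Proof.* The composition of the canonical maps $X\to\operatorname{Ind}_{\Theta'}^\Theta X\to X$ is multiplication by $[\Theta:\Theta']$. Induction carries permutation lattices to permutation lattices. So if $m$ is an exponent for $\Theta'$, then $m[\Theta:\Theta']$ is an exponent for $\Theta$. ∎

**Lemma 1.3.** *Let $\Phi$ be a root system with $p\notin S(\Phi')$ for every irreducible component $\Phi'$. Then the root lattice $\mathbb Z\Phi$ is admissible for $\operatorname{Aut}(\Phi)$.*

*Proof.* The group $\operatorname{Aut}(\Phi)$ is a product of wreath products $\operatorname{Aut}(\Phi')\wr\mathfrak S_r$. Summing $r$ copies of a factorization for $\Phi'$ gives one for the wreath product. So we may assume that $\Phi$ is irreducible. In each case we apply Lemma 1.2.

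*Type $A_{n-1}$.* The root lattice is the kernel of the sum map $\mathbb Z^n\to\mathbb Z$. The $\mathfrak S_n$-equivariant map
$$x\longmapsto nx-\Bigl(\sum x_i\Bigr)(1,\dots,1)$$
sends $\mathbb Z^n$ into the root lattice and restricts on it to multiplication by $n$. Hence the root lattice is admissible for $\mathfrak S_n$ whenever $p\nmid n$. The index of $\mathfrak S_n$ in $\operatorname{Aut}(\Phi)$ is at most $2$.

*Types $B_n$, $C_n$, $D_n$.* As $p$ is odd, $\mathbb Z\Phi\otimes\mathbb Z_{(p)}=\mathbb Z_{(p)}^n$. This is a permutation module for $\mathfrak S_n$. The index of $\mathfrak S_n$ in $\operatorname{Aut}(\Phi)$ is a power of $2$, multiplied by $3$ in type $D_4$.

*Types $G_2$, $F_4$.* Here $p\geq5$ does not divide $|\operatorname{Aut}(\Phi)|$.

*Types $E_6$, $E_7$, $E_8$.* We use the following subsystems $\Phi'$ of maximal rank and subgroups $\Theta'$ of their Weyl groups.

| $\Phi$ | $\Phi'$ | $[\mathbb Z\Phi:\mathbb Z\Phi']$ | $\Theta'$ | $[\operatorname{Aut}(\Phi):\Theta']$ |
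|---|---|---|---|---|
| $E_6$ | $A_5\times A_1$ | $2$ | $\mathfrak S_6$ | $144$ |
| $E_7$ | $A_7$ | $2$ | $\mathfrak S_8$ | $72$ |
| $E_8$ | $A_8$ | $3$ | $\mathfrak S_9$ | $1920$ |

In each row both indices are prime to $p$. Since $p\geq5$ does not divide $6$, $8$ or $9$, the computation in type $A$ shows that $\mathbb Z\Phi'$ is admissible for $\Theta'$. In the first row, $\Theta'$ acts trivially on the summand $A_1$. ∎

**Lemma 1.4.** *Let $T_0$ be a split torus with a $\Theta$-action such that $X_*(T_0)$ is admissible with exponent $m$. If $A$ is semilocal and $Q$ is a $\Theta$-bundle over $A$, then $m$ annihilates $H^1(A,Q\times^\Theta T_0)$.*

*Proof.* After twisting by $Q$, multiplication by $m$ factors through a torus $\operatorname{Res}_{A'/A}\mathbb G_m$ with $A'$ finite étale over $A$. The first cohomology of this torus is $\operatorname{Pic}(A')$, which vanishes because $A'$ is semilocal. ∎

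### 1.2. Tame reductive groups

Let $G_0$ be a pinned split reductive group over $\mathbb F_p$, with maximal torus $T_0$, normalizer $N_0$ of $T_0$, and Weyl group $W_0$. The pinning gives
$$\operatorname{Aut}(G_0)=G_0^{\rm ad}\rtimes\operatorname{Out}(G_0)$$
by [SGA3, XXIV, 1.3]. For a finite subgroup $\Omega\subseteq\operatorname{Out}(G_0)$, put
$$\mathcal A=G_0^{\rm ad}\rtimes\Omega,\qquad\Theta=W_0\rtimes\Omega .$$

**Lemma 1.5.** *Let $G$ be a tame reductive group scheme over a connected $\mathbb F_p$-algebra $A$. There are $G_0$ and $\Omega$ as above such that*

1. *$G$ is the twist of $G_0$ by an $\mathcal A$-bundle, and*
2. *the $\Theta$-lattices $X_*(T_0)$ and $X_*(T_0^{\rm ad})$ are admissible.*

*Proof.* Let $G_0$ be the split form of $G$. The group $\operatorname{Out}(G_0)$ acts faithfully on the pair formed by the Dynkin diagram and $X_*(\operatorname{rad}G_0)$. So the $\operatorname{Out}(G_0)$-bundle attached to $G$ becomes trivial on any connected finite Galois covering that splits both the Dynkin scheme and the radical of $G$. It is therefore given by a homomorphism from the Galois group to $\operatorname{Out}(G_0)$. Let $\Omega$ be its image. Then (1) holds, and $\Omega$ acts on $X_*(\operatorname{rad}G_0)$ through a quotient of order prime to $p$.

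Let $\Phi$ be the root system of $G_0$. The indices of the inclusions
$$\mathbb Z\Phi^\vee\oplus X_*(\operatorname{rad}G_0)\subseteq X_*(T_0),\qquad \mathbb Z\Phi^\vee\subseteq X_*(T_0^{\rm ad})$$
divide the index of connection of $\Phi$, which is prime to $p$ by tameness. Now (2) follows from Lemma 1.3 for $\Phi^\vee$ and Lemma 1.2 for the radical. ∎

## 2. Periodicity of bundles

### 2.1. Extensions of finite groups by tori

Let $A$ be a ring, and let
$$1\to T\to N\to W\to1$$
be an exact sequence of affine $A$-group schemes, with $T$ a torus and $W$ finite étale. For a $W$-bundle $Q$, put $T_Q=Q\times^WT$.

**Proposition 2.1.** *Let $q,m\geq1$ be coprime integers. Suppose that $m$ annihilates $H^1(A,T_Q)$ for every $W$-bundle $Q$. Let $\varphi$ be an endomorphism of $N$ that induces the $q$-th power map on $T$ and the identity on $W$. Put $n=rm$, where $r$ is the order of $q$ modulo $m$.*

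*Then every $N$-bundle $P$ admits an $A$-morphism $f\colon P\to P$ that induces the identity on $P/T$ and satisfies*
$$f(x\nu)=f(x)\,\varphi^n(\nu)\qquad(x\in P,\ \nu\in N).$$
*In particular, $\varphi_*^nP\cong P$.*

*Proof.* Put $Q=P/T$. By a *lift* we mean an $N$-bundle $P'$ together with an isomorphism $P'/T\cong Q$. Any two lifts are locally isomorphic, and the automorphism sheaf of each lift is canonically $T_Q$. Thus the isomorphisms between two lifts $P'$ and $P''$ form a $T_Q$-bundle. Denote its class by
$$d(P',P'')\in H^1(A,T_Q).$$
This class vanishes exactly when the two lifts are isomorphic. Composition of isomorphisms gives
$$d(P',P''')=d(P',P'')+d(P'',P''').$$

Since $\varphi$ induces the identity on $W$, the functor $\varphi_*$ carries lifts to lifts. On automorphism sheaves it induces the $q$-th power map of $T_Q$. Hence
$$d(\varphi_*P',\varphi_*P'')=q\,d(P',P'').$$
It follows that
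$$d(P,\varphi_*^nP)=(1+q+\dots+q^{n-1})\,d(P,\varphi_*P).$$
The coefficient equals
$$(1+q+\dots+q^{r-1})(1+q^r+\dots+q^{r(m-1)}),$$
and its second factor is divisible by $m$. So there is an isomorphism of lifts $\varphi^n_*P\to P$. We obtain $f$ by composing it with the canonical map $P\to\varphi_*^nP$. ∎

**Lemma 2.2.** *Let $A$ be semilocal, and let $H$ be a smooth affine $A$-group scheme with $H^0$ reductive and $H/H^0$ finite étale. Let $N\subseteq H$ be the normalizer of a maximal torus of $H^0$. Then $H^1(A,N)\to H^1(A,H)$ is surjective.*

*Proof.* Maximal tori are étale locally conjugate. So for an $H$-bundle $P$, the quotient $P/N$ is the scheme of maximal tori of the reductive group scheme $P\times^HH^0$. It has a section, because reductive group schemes over semilocal rings have maximal tori ([SGA3, XIV, 3.20] with its footnote; see also [CGR]). ∎

### 2.2. Groups defined over $\mathbb F_p$

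**Theorem 2.3.** *Let $\Gamma$ be a smooth affine group over $\mathbb F_p$ whose identity component is reductive with a split maximal torus $T$. Let $N$ be the normalizer of $T$ in $\Gamma$. Suppose that $W=N/T$ is constant and that $X_*(T)$ is an admissible $W$-lattice.*

*Then there is an $n\geq1$ such that $F^{n*}P\cong P$ for every semilocal $\mathbb F_p$-algebra $A$ and every $\Gamma$-bundle $P$ over $A$.*

*Proof.* The Frobenius endomorphism of $\Gamma$ preserves $N$. It is the $p$-th power map on the split torus $T$ and the identity on the constant group $W$. Let $m$ be an exponent of $X_*(T)$. By Lemma 1.4, Proposition 2.1 applies to $N_A$ with $q=p$, and the resulting $n$ does not depend on $A$.

By Lemma 2.2, $P$ is induced from an $N$-bundle. Hence $\mathrm{Fr}^n_*P\cong P$, and we conclude by (0.1). ∎

By Lemma 1.5, the theorem applies to tame split reductive groups, which proves Theorem C. It also applies to the group $\mathcal A$ of that lemma.

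## 3. Invariance under universal homeomorphisms

### 3.1. A Frobenius endomorphism for twisted groups

Fix $G_0$ and $\Omega$ satisfying Lemma 1.5(2).

**Proposition 3.1.** *There is an $n\geq1$, depending only on $G_0$ and $\Omega$, with the following property. For every semilocal $\mathbb F_p$-algebra $A$ and every twist $G$ of $G_0$ by an $\mathcal A$-bundle over $A$, the map*
$$F^{n*}\colon H^1(A,G)\longrightarrow H^1(A,F^{n*}G)$$
*is bijective.*

*Proof.* We construct an endomorphism $\varphi$ of $G$, relate it to $F^{n*}$, and show that it acts with finite order on $H^1(A,G)$.

*Step 1: construction of $\varphi$.* Let $\widehat N\subseteq\mathcal A$ be the normalizer of $T_0^{\rm ad}$, so that $\widehat N/T_0^{\rm ad}=\Theta$. By Lemma 2.2,
$$G=P\times^{\widehat N}G_0$$
for an $\widehat N$-bundle $P$. Apply Lemma 1.4 and Proposition 2.1 to the Frobenius endomorphism of $\widehat N$. We obtain an integer $n$, depending only on $G_0$ and $\Omega$, and a map $f\colon P\to P$ that induces the identity on $Q_0:=P/T_0^{\rm ad}$ and satisfies $f(x\nu)=f(x)\mathrm{Fr}^n(\nu)$.

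The action of $\widehat N$ on $G_0$ is defined over $\mathbb F_p$, so it commutes with Frobenius. Therefore
$$\varphi\colon G\to G,\qquad [x,g]\longmapsto[f(x),\mathrm{Fr}^n(g)]$$
is a well-defined endomorphism of $A$-group schemes.

*Step 2: comparison with $F^{n*}$.* A local section of $P$ identifies $G$ with $G_0$, and $\varphi$ with $\mathrm{Fr}^n$ followed by an automorphism. The relative Frobenius of the smooth group $G$ is faithfully flat, so these local factorizations are unique and glue. Thus $\varphi=\beta\circ\mathrm{Fr}^n$ for an isomorphism $\beta\colon F^{n*}G\to G$. By (0.1),
$$\varphi_*=\beta_*\circ F^{n*}\quad\text{on }H^1(A,G).$$
It remains to prove that $\varphi_*$ is bijective.

*Step 3: finite order.* Let $T\subseteq N\subseteq G$ and $W=N/T$ be the twists of $T_0$, $N_0$ and $W_0$ by $P$. Then $T$ is a maximal torus of $G$ with normalizer $N$, and $\varphi$ preserves both.

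The torus $T_0^{\rm ad}$ acts trivially on $T_0$ and on $W_0$, and $f(x)$ differs from $x$ by a section of $T_0^{\rm ad}$. Hence $\varphi$ is the $p^n$-th power map on $T$ and the identity on $W$.

We have $T=Q_0\times^\Theta T_0$, and $W$ is a subgroup of the automorphism group of the $\Theta$-bundle $Q_0$. So for every $W$-bundle $Q$, the torus $T_Q$ is the twist of $T_0$ by the $\Theta$-bundle $Q\times^WQ_0$. By Lemma 1.4, an exponent of $X_*(T_0)$ annihilates $H^1(A,T_Q)$.

Proposition 2.1, with $q=p^n$, now shows that a power of $\varphi_*$ is the identity on $H^1(A,N)$. By Lemma 2.2, the same power is the identity on $H^1(A,G)$. ∎

### 3.2. The invariance theorem

**Theorem 3.2.** *Let $A\to B$ be a homomorphism of semilocal $\mathbb F_p$-algebras that induces a universal homeomorphism on spectra. For every tame reductive $A$-group scheme $G$, the map $H^1(A,G)\to H^1(B,G)$ is bijective.*

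*Proof.* By [BS, Lemma 3.8], $A^{\rm perf}\to B^{\rm perf}$ is an isomorphism. As $G_B$ is also tame, it suffices to treat $B=A^{\rm perf}$. A semilocal ring is a finite product of connected ones, so we may assume that $A$ is connected.

Choose $G_0$ and $\Omega$ by Lemma 1.5, and $n$ by Proposition 3.1. Since $G$ and its bundles are of finite presentation,
$$H^1(A^{\rm perf},G)=\operatorname{colim}_jH^1(A,F^{jn*}G),$$
with transition maps $F^{n*}$. Every $F^{jn*}G$ is a twist of $G_0$ by an $\mathcal A$-bundle. So all transition maps are bijective by Proposition 3.1. ∎

**Corollary 3.3.** *Let $k'/k$ be a purely inseparable extension in characteristic $p$. Let $G$ be an absolutely almost simple $k$-group such that $p$ is not in Serre's set for $G$. Then $H^1(k,G)\to H^1(k',G)$ is injective. It is bijective whenever $G$ is tame.*

*Proof.* The only case not covered by Theorem 3.2 is type $G_2$ with $p=3$. There bundles correspond to octonion algebras, which are determined by their norm forms. Injectivity then follows from Springer's theorem on extensions of odd degree. ∎

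### 3.3. Necessity of the hypothesis on $p$

Let $t(G)$ be the torsion index of a split semisimple group $G$. By a theorem of Grothendieck, there is a $G$-bundle over some extension of the ground field all of whose finite splitting fields have degree divisible by $t(G)$. For the types $F_4$, $E_6$, $E_7$, $E_8$, the prime divisors of $t(G)$ are exactly the elements of $S(\Phi)$. See [Tot] for both facts.

**Proposition 3.4.** *Let $G$ be split semisimple over $\mathbb F_p$ with $p\mid t(G)$. There are a field $k$ of characteristic $p$ and a nontrivial $G$-bundle over $k$ that becomes trivial over $k^{\rm perf}$.*

*Proof.* Let $P$ be a bundle over a field $k_0$ as in Grothendieck's theorem. Let $k$ be the fixed field of a $p$-Sylow subgroup of the absolute Galois group of $k_0$. All finite subextensions of $k/k_0$ have degree prime to $p$, so $P_k$ is nontrivial.

The perfect field $k^{\rm perf}$ has characteristic $p$ and a pro-$p$ absolute Galois group. Its cohomological dimension is therefore at most $1$. Hence $H^1(k^{\rm perf},G)$ is trivial by Steinberg's theorem [Ste, Theorem 1.9]. ∎

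## 4. Applications

### 4.1. Points of twisted forms

**Proposition 4.1.** *Let $\Gamma$ be as in Theorem 2.3, acting on an $\mathbb F_p$-scheme $Y_0$ of finite type. Let $P$ be a $\Gamma$-bundle over a semilocal $\mathbb F_p$-algebra $A$, and put $Y=P\times^\Gamma Y_0$. If $Y(A^{\rm perf})$ is nonempty, then so is $Y(A)$.*

*Proof.* The algebraic space $Y$ is of finite presentation, so $F^{j*}Y$ has a section over $A$ for all large $j$. Take $j$ divisible by the integer $n$ of Theorem 2.3. Then $F^{j*}Y=(F^{j*}P)\times^\Gamma Y_0\cong Y$. ∎

**Corollary 4.2.** *In the situation of Theorem 3.2, the groups $G$ and $G_B$ have parabolic subgroups of the same types.*

*Proof.* We may assume that $A$ is connected. Types are sections of a finite étale scheme, so they are the same over $A$ and over $B$.

Write $G$ as in Lemma 1.5. A type over $A$ reduces the structure group $\mathcal A$ to $G_0^{\rm ad}\rtimes\Omega'$, where $\Omega'\subseteq\Omega$ is the stabilizer of a type of $G_0$. Apply Proposition 4.1 to this group, acting on the corresponding flag variety of $G_0$, and use $A^{\rm perf}=B^{\rm perf}$. ∎

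### 4.2. Bundles on the projective line

**Corollary 4.3.** *Let $k'/k$ be a purely inseparable extension in characteristic $p$, and let $G$ be a tame reductive $k$-group. Then $H^1(\mathbb P^1_k,G)\to H^1(\mathbb P^1_{k'},G)$ is bijective.*

*Proof.* By the classification in [Wed], the source is the set of isomorphism classes of pairs $(P,\mu)$, where $P$ is a $G$-bundle over $k$ and $\mu$ is a cocharacter of $G'=\operatorname{Aut}(P)$. This identification is compatible with field extensions. By Theorem 3.2, it remains to compare the conjugacy classes of cocharacters of $G'$ over $k$ and over $k'$.

Let $S\subseteq G'$ be a maximal split torus. By Corollary 4.2, a minimal parabolic subgroup of $G'$ remains minimal over $k'$. The maximal split subtorus of the center of the centralizer of $S$ does not grow under a purely inseparable extension. Therefore $S_{k'}$ is again maximal split.

The relative root systems over $k$ and $k'$ thus agree. Over both fields, the conjugacy classes of cocharacters are the orbits of the relative Weyl group on $X_*(S)$ [BT]. ∎

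### 4.3. Generically trivial bundles

We use two published cases of the Grothendieck–Serre conjecture. A generically trivial bundle for a reductive group scheme is trivial if the base is a regular semilocal domain containing a field [FP], [Pan], or a discrete valuation ring [Nis], [Guo1].

**Theorem 4.4.** *Let $A$ be a semilocal $\mathbb F_p$-algebra with $A^{\rm perf}\cong B^{\rm perf}$ for a regular semilocal domain $B$. Let $\kappa$ be the residue field at the unique generic point of $\operatorname{Spec}A$. For every tame reductive $A$-group scheme $G$, the map $H^1(A,G)\to H^1(\kappa,G)$ is injective.*

*Proof.* Inner twists of tame groups are tame. So it suffices to show that a $G$-bundle $E$ with $E(\kappa)\neq\emptyset$ is trivial.

The ring $A^{\rm perf}$ is a filtered colimit of copies of $B$, and $\kappa^{\rm perf}$ is the colimit of their fraction fields. Hence the base change of $(G,E)$ to $A^{\rm perf}$ descends to a reductive group scheme and a generically trivial bundle over one of these copies. That bundle is trivial by [FP], [Pan].

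Thus $E$ is trivial over $A^{\rm perf}$. By Theorem 3.2, it is trivial over $A$. ∎

In particular, let $X$ be an integral variety that is finite and purely inseparable over a smooth variety. Then generically trivial bundles for tame groups on $X$ are Zariski locally trivial, although $X$ may be singular and even nonnormal.

**Theorem 4.5.** *Let $R$ be a noetherian normal semilocal domain with fraction field $K$ and $p\neq0$. Suppose that $R/pR$ is nonzero and has the same perfection as a regular semilocal domain. Let $G$ be a reductive $R$-group scheme that is tame modulo $p$.*

1. *Two $G$-bundles over $R$ that are isomorphic over $K$ are isomorphic over $R/pR$.*
2. *If $(R,pR)$ is henselian, then $H^1(R,G)\to H^1(K,G)$ is injective.*

*Proof.* By twisting, it suffices to consider a single generically trivial bundle $E$.

Since $\operatorname{Spec}R/pR$ is irreducible, there is a unique minimal prime $\mathfrak p$ over $p$. The ring $R_{\mathfrak p}$ is a discrete valuation ring. So $E$ is trivial over $R_{\mathfrak p}$ by [Nis], [Guo1], and hence over its residue field. Theorem 4.4 for $A=R/pR$ now gives (1).

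In case (2), the resulting section over $R/pR$ lifts to $R$, because $E$ is smooth and affine (see [BC, §2.1]). ∎

**Example 4.6.** Let $e\geq1$ and $h\in(y_1,\dots,y_n)^2\subseteq\mathbb Z[y_1,\dots,y_n]$. Let $R$ be the henselization along $p$ of
$$\mathbb Z[y_1,\dots,y_n,z]_{(p,y,z)}\big/\bigl(p-z^{p^e}-h(y)\bigr).$$
This is a regular local ring of dimension $n+1$. It is ramified, since $p$ lies in the square of its maximal ideal. The ring
$$R/pR=\mathbb F_p[y]_{(y)}[z]\big/\bigl(z^{p^e}+h(y)\bigr)$$
is finite and purely inseparable over the regular ring $\mathbb F_p[y]_{(y)}$.

Hence Theorem 4.5 proves the Grothendieck–Serre conjecture over $R$ for every reductive group scheme that is tame modulo $p$. This includes all forms of $E_8$ if $p\geq7$, and all forms of $D_4$, $F_4$, $E_6$ and $E_7$ if $p\geq5$. For $n\geq1$ the local ring $R$ is not henselian, so this does not follow from the known case of henselian local rings.

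## References

[BC] A. Bouthier, K. Česnavičius, *Torsors on loop groups and the Hitchin fibration*, Ann. Sci. Éc. Norm. Supér. 55 (2022).

[BS] B. Bhatt, P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. 209 (2017).

[BT] A. Borel, J. Tits, *Groupes réductifs*, Publ. Math. IHÉS 27 (1965).

[CGR] V. Chernousov, P. Gille, Z. Reichstein, *Reduction of structure for torsors over semilocal rings*, Manuscripta Math. 126 (2008).

[FP] R. Fedorov, I. Panin, *A proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing infinite fields*, Publ. Math. IHÉS 122 (2015).

[Guo1] N. Guo, *The Grothendieck–Serre conjecture over semilocal Dedekind rings*, Transform. Groups 27 (2022).

[Guo2] N. Guo, *Grothendieck–Serre for quasi-split groups over two-dimensional regular local rings*, arXiv:2611.29864.

[Liu] F. Liu, *The unramified Grothendieck–Serre conjecture*, arXiv:2609.20015.

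[LS] H. Lange, U. Stuhler, *Vektorbündel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe*, Math. Z. 156 (1977).

[Nis] Y. Nisnevich, *Espaces homogènes principaux rationnellement triviaux et arithmétique des schémas en groupes réductifs sur les anneaux de Dedekind*, C. R. Acad. Sci. Paris 299 (1984).

[Pan] I. Panin, *Proof of the Grothendieck–Serre conjecture on principal bundles over regular local rings containing a field*, Izv. Math. 84 (2020).

[Ser] J.-P. Serre, *Cohomologie galoisienne: progrès et problèmes*, Séminaire Bourbaki, Exp. 783, Astérisque 227 (1995).

[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes*, Lecture Notes in Math. 151–153, Springer, 1970.

[Ste] R. Steinberg, *Regular elements of semisimple algebraic groups*, Publ. Math. IHÉS 25 (1965).

[Tot] B. Totaro, *The torsion index of $E_8$ and other groups*, Duke Math. J. 129 (2005).

[Wed] T. Wedhorn, *Extension and lifting of $G$-bundles for stacks*, arXiv:2311.05151.
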